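\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathcal C}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}
\title{Emergence of the Dual Cascade from Arbitrary Data\\
for the Forced Wave Kinetic Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
We prove that the Kolmogorov--Zakharov dual cascade develops from arbitrary data for the forced isotropic cubic wave kinetic equation with absorption at zero frequency. The force is any nonzero nonnegative continuous function of compact support. The datum is any nonnegative measure of finite mass and energy. We construct global solutions by a vanishing regularization and show that each of them approaches
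\[
\Big(\frac{j_E}{6\pi-24\log2}\Big)^{1/3}\omega^{-3/2}(\log\omega)^{-1/3}
\qquad\text{for }1\ll\omega\ll t(\log t)^{1/3},
\]
where $j_E$ is the rate of energy injection. Conservation of energy excludes any larger range.

At low frequencies these solutions carry the injected mass flux and obey the scaling of $\omega^{-7/6}$ in time average, up to one logarithm. The two cascades in the dynamic scenario of Collot, Dietert, and Germain are thus obtained without a smallness assumption. Convergence of the entire solution to a stationary state is not proved.

The main tool is a one-sided comparison principle between arbitrary solutions and convex barriers. No linearized stability theory and no numerical input is used.
\end{abstract}
\tableofcontents

\section{Equation, weights, and main results}
\subsection{Introduction}

Wave turbulence theory predicts that a weakly nonlinear wave system, pumped at a fixed scale, forgets its initial state. The conserved quantities supplied by the pump are carried away through frequency space, and the spectrum approaches profiles that depend only on the rates of injection \cite{ZLF,Naz}. For the cubic Schr\"odinger equation, the underlying kinetic equation was derived, without forcing, by Deng and Hani \cite{DH}. The prediction itself concerns large solutions of the forced kinetic equation.

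For isotropic spectra in dimension three, with $\omega=|k|^2$, this equation is
\begin{equation}\label{eq:PDE}
\partial_tf=\C(f)+\phi(\omega),\qquad
\C(f)(\omega_1)=\iint W\big[(f_1+f_2)f_3f_4-(f_3+f_4)f_1f_2\big]\dd\omega_3\dd\omega_4 .
\end{equation}
Here $f_i=f(\omega_i)$, $\omega_2=\omega_3+\omega_4-\omega_1$, all frequencies are positive, and $W=\min_i\sqrt{\omega_i}/\sqrt{\omega_1}$. Throughout, $\phi$ is continuous, nonnegative, and not identically zero. Its support is compact, and we choose the unit of frequency so that it lies in $[0,1]$. Mass and energy are injected at the rates
\[
j_M=\int\omega^{1/2}\phi\dd\omega,\qquad j_E=\int\omega^{3/2}\phi\dd\omega .
\]
The mass is expected to flow to zero along the Kolmogorov--Zakharov spectrum $f_M=\omega^{-7/6}$, and the energy to infinity along $\omega^{-3/2}$. Collot, Dietert, and Germain \cite[Section~1.3]{CDG} proposed as their \emph{dynamic ideal scenario} that solutions with arbitrary data converge to a stationary state with these two tails.

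The second power law is only a formal solution. Following Kraichnan's argument for two-dimensional fluids \cite{Kr}, it was proposed in \cite{DNPZ,Naz} to correct it by a logarithm. Zhu, Semisalov, Krstulovic, and Nazarenko \cite{ZSKN1} derived the factor $(\log\omega)^{-1/3}$ and a prefactor formally. Their simulations \cite{ZSKN2} show this spectrum forming behind a moving front.

The rigorous results on these spectra are perturbative and concern $f_M$. Escobedo, Mischler, and Vel\'azquez \cite{EMV1,EMV2} analyzed the linearization at $f_M$ and obtained local solutions with this singularity. Stationary solutions near $f_M$ were constructed in \cite{CDG} for small forces. Wang \cite{Wang} recently proved that small perturbations of $f_M$ stay small for all time and converge under small steady forcing, leaving arbitrary data and the high-frequency tail open. See \cite{CKN} for a numerical study. In \cite{CDG,Wang} the solution has infinite mass, and the inverse cascade is fed from infinity. It is not produced by the force. For large data, Escobedo and Vel\'azquez \cite{EV} studied the unforced equation, mainly with a condensate that keeps interacting.

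We treat arbitrary data of finite mass and energy and forces of any size. As in \cite{CDG}, mass that reaches $\omega=0$ is absorbed. We prove that the log-corrected direct cascade appears at all large times, and we compute its constant. We also prove the inverse cascade in an averaged form.

The main difficulty is that there is no reference solution to perturb. Moreover, Dirac masses are equilibria of $\C$, so concentration must be excluded at every scale. Our starting point is an identity at a point where a solution touches a convex decreasing function from above. Every term that is quadratic or cubic in their difference is then nonnegative. This gives pointwise lower bounds with no assumption on the solution.

At a large frequency $a$, the dominant collisions involve one wave of much lower frequency. The equation then becomes quadratic, with the mass below $a$ as a coefficient. We bound this mass uniformly in time by a descending induction on $a$. A strong maximum principle and the energy balance then determine both the coefficient and the spectrum.

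\subsection{Weights and the flux potential}
We work with the mass measure $\dd g=\sqrt\omega f\dd\omega$ on $(0,\infty)$. For $0<a\le b$ set
\[
M(a)=g((0,a]),\qquad U(a)=\int\min(a,\omega)\dd g,\qquad V(a,b)=\frac{U(a)}a-\frac{U(b)}b .
\]
The weight defining $V(a,b)$ lies between $\frac12\one_{[a,b/2]}$ and $\min(1,\omega/a)\one_{(0,b]}$. We put $V(0,b)=\int(1-\omega/b)_+\dd g$.

Let $\rho(s)=\min(s^{1/2},s^{-1/2})$. Fix a smooth function $\varphi>0$ with $\varphi(s)=s$ for $s\le1$ and $\varphi(s)=s^{-1/2}$ for $s\ge2$. Define
\begin{align*}
N_a&=\int\min\big(1,\sqrt{a/\omega}\big)\dd g,& X_a&=\int\varphi(\omega/a)\dd g,\\
Y_a&=\int\rho(\omega/a)\dd g,& Y_a^+&=\int_{\omega\ge a/2}\sqrt{a/\omega}\dd g .
\end{align*}
Thus $N_a$ is a smoothed mass below $a$, and the other three measure the mass near $a$. For $f=\omega^{-p}$ with $1<p<3/2$, $N_a$ is a multiple of $a^{3/2-p}$.

For $x\le y\le z$ and $w=x+y-z$, let
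\begin{equation}\label{eq:k}
k(a;x,y,z)=\frac2{\sqrt{yz}}\Big[(y-x-|z-a|)_++\sqrt{w_+/x}\,\min(a-w,\,z-y,\,z-a)_+\Big].
\end{equation}
Extend $k$ symmetrically in $(x,y,z)$, and define the \emph{flux potential}
\[
K(a)=K[g](a)=\frac16\iiint k(a;x,y,z)\dd g(x)\dd g(y)\dd g(z)\ge0 .
\]
Then $\sqrt\omega\,\C(f)=K''$, the mass flux is $-K'$, and the energy flux is $K-aK'$. The ideal dual cascade has $K=U_\phi$, where
\[
U_\phi(a)=\int\min(a,\omega)\sqrt\omega\,\phi\dd\omega .
\]
Indeed, $U_\phi(a)=j_Ma$ below the support of $\phi$, and $U_\phi(a)=j_E$ for $a\ge1$.

\subsection{Solution class and the main results}
\begin{definition}[Weak solution]
A vaguely continuous family $g(t)$, $t\ge0$, of nonnegative measures on $(0,\infty)$, with mass locally bounded in time, is a weak solution of \eqref{eq:PDE} if
\begin{equation}\label{eq:weak}
U(t,a)=U(0,a)+tU_\phi(a)-\int_0^tK(s,a)\dd s\qquad(t,a>0).
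\end{equation}
\end{definition}
This is the usual weak formulation for test functions that vanish at zero. In the terminology of \cite{EV,CDG}, the condensate does not interact.

Let $G[f]=\iint Wf_2f_3f_4$. Fix a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $\eps>0$ consider
\begin{equation}\label{eq:reg}
\partial_tf=\C(f)+\phi-\sigma,\qquad \sigma=\big(1-\chi(\omega/\eps)\big)\chi(\eps^2f)\,(G[f]+\phi).
\end{equation}
The sink $\sigma$ acts only where $\omega\le2\eps$ and $f\ge\eps^{-2}$. Fix any number $m_0\ge1$. A \emph{regularized solution} is the global solution of \eqref{eq:reg} given by Lemma~\ref{lem:app}, for a continuous compactly supported datum with $0\le f(0)\le\eps^{-2}$ and $\int(1+\omega)\dd g(0)\le m_0$.

\begin{definition}[Limit solution]
A family $g(t)$ is a limit solution if there are regularized solutions with $\eps_n\to0$ such that $g_n(t)\to g(t)$ vaguely on $(0,\infty)$ for every $t\ge0$.
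\end{definition}

The constants in the following theorems depend only on $\phi$ and $m_0$.

\begin{theorem}[Global existence]\label{thm:exist}
Every nonnegative measure $g_0$ on $(0,\infty)$ with $\int(1+\omega)\dd g_0<m_0$ is the datum of a limit solution. Every limit solution is a weak solution, and
\[
M(t,a)\le C\log^{2/3}(2+a)\qquad(t\ge0,\ a>0).
\]
\end{theorem}

Our main result identifies the spectrum above the forcing scale. Set
\[
\kappa_0=4\pi-16\log2,\qquad C_E=\Big(\frac{2j_E}{3\kappa_0}\Big)^{1/3},\qquad
f_E(\omega)=\frac{C_E}{\omega^{3/2}(\log\omega)^{1/3}},\qquad \dd g_E=\sqrt\omega f_E\dd\omega .
\]

\begin{theorem}[The direct cascade]\label{thm:direct}
For every $\eta>0$ there is $R$ with the following property. If $g$ is a limit solution, $a\ge R$, and $t\ge Ra(\log a)^{-1/3}$, then
\begin{equation}\label{eq:direct}
g(t)\ge(1-\eta)g_E\quad\text{on }(a,2a),\qquad g(t)((a,2a))\le(1+\eta)\,g_E((a,2a)).
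\end{equation}
Moreover, $g(t)((0,\infty))=\big(\tfrac32C_E+o(1)\big)(\log t)^{2/3}$ as $t\to\infty$.
\end{theorem}

Thus the relative error in total variation on $(a,2a)$ is at most $3\eta$, at every sufficiently late time. The range is optimal. The energy of $g_E$ on $(a,2a)$ is comparable to $a(\log a)^{-1/3}$, while the energy of $g(t)$ is at most $m_0+j_Et$.

\begin{theorem}[The inverse cascade]\label{thm:inverse}
There are $\tau_0,c,C>0$ such that, for every limit solution and all $0<a\le1$, $t\ge1$, $\tau\ge\tau_0$, the average $\langle\cdot\rangle$ over $[t,t+\tau]$ satisfies
\begin{gather}
\big|\langle K(a)\rangle-U_\phi(a)\big|\le Ca\,\tau^{-1}(\log\tau)^{2/3},\label{eq:fluxlaw}\\
ca\le\langle N_a^3\rangle\le Ca\log(2/a),\qquad \langle N_a^2\rangle\le Ca^{2/3}.\label{eq:moments}
\end{gather}
\end{theorem}

The first estimate says that the mean fluxes balance the force. The second is satisfied by $\omega^{-7/6}$ and by no other power law.

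These theorems fall short of the scenario of \cite{CDG} in three respects. We do not prove that $g(t)$ converges at a fixed frequency. At zero we obtain the exponent in time average, and not a limiting coefficient. Finally, uniqueness of weak solutions is not addressed, and the theorems concern all limit solutions.

\begin{remark}[The constant]
In the normalization of \cite{ZSKN1}, the energy flux is $P=8\pi^4j_E$, and
\[
f_E=(24\pi^4\kappa_0)^{-1/3}P^{1/3}|k|^{-3}(\log|k|)^{-1/3}.
\]
The prefactor is about $6.62\cdot10^{-2}$, whereas \cite{ZSKN1} reports $5.26\cdot10^{-2}$. The number $\kappa_0$ already appears there. However, that formal computation assigns a common value to the logarithms of the four interacting frequencies. The proof below shows that the lowest frequency is spread over all logarithmic scales.
\end{remark}

\subsection{Provenance, organization, and notation}
\noindent\textbf{Provenance.}
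This paper was written by an AI system. The positivity of $K$ is the monotonicity formula of Escobedo and Vel\'azquez \cite{EVN,EV}, and the quadratic operator below is that of Kierkels and Vel\'azquez \cite{KV}. Spreading positivity by the gain term and by barriers is familiar from the Boltzmann equation \cite{PW,IMS}. The two-point barrier in Lemma~\ref{lem:band} adapts the modulus of continuity method of Kiselev, Nazarov, and Volberg \cite{KNV}.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:kernel} recalls the weak formulation and estimates its kernel. Section~\ref{sec:comparison} develops the comparison principle. Section~\ref{sec:uniform} proves bounds uniform in time, and Section~\ref{sec:inverse} deduces Theorems~\ref{thm:exist} and~\ref{thm:inverse}. Sections~\ref{sec:lower} and~\ref{sec:direct} prove Theorem~\ref{thm:direct}. The appendix solves \eqref{eq:reg}.

\medskip\noindent\textbf{Notation.}
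\begin{itemize}
\item The letters $c,C$ denote positive constants that may depend on $\phi$ and $m_0$, but never on $T$ or $\eps$. Subscripts indicate further dependence.
\item We write $\ell(a)=(\log a)^{1/3}$ and $m_T=m_0+(j_M+j_E)T$.
\item We write $\theta(s)=(1-s)_+^2$, $F(x)=x^{-3/2}$, and $\dd\gamma=\dd x/x$.
\end{itemize}

\section{External results and kernel estimates}\label{sec:kernel}

We use one result from the literature.

\begin{proposition}[{\cite[Section~4]{EVN}, \cite{EV}}]
Let $f$ be continuous with $|f|\le C(1+\omega)^{-3}$, and let $\psi$ be Lipschitz. With $w=x+y-z$,
\begin{multline*}
\int\sqrt\omega\,\C(f)\psi=2\iiint_{x<y<z}\Big(\sqrt x\,\big[\psi(z+y-x)+\psi(z-y+x)-2\psi(z)\big]\\
+\sqrt{w_+}\,\big[\psi(z)+\psi(w)-\psi(x)-\psi(y)\big]\Big)f(x)f(y)f(z)\dd x\dd y\dd z .
\end{multline*}
\end{proposition}

The choice $\psi=(\omega-a)_+$ gives $K(a)$, and affine functions give zero. Hence a regularized solution satisfies
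\begin{gather}
\partial_tU(a)=U_\phi(a)-K(a)-\int\min(a,\omega)\sqrt\omega\,\sigma\dd\omega,\label{eq:U}\\
\partial_tV(a,b)\le\frac{U_\phi(a)}a-\frac{K(a)}a+\frac{K(b)}b .\label{eq:V}
\end{gather}
Other test functions are obtained from $\psi(\omega)=-\int\psi''(a)\min(a,\omega)\dd a$. The mass is at most $m_0+j_Mt$, and the energy is at most $m_0+j_Et$. Since $\sigma$ vanishes for $\omega\ge2\eps$,
\begin{equation}\label{eq:sink}
\int_0^T\!\!\int\omega^{3/2}\sigma\dd\omega\dd t\le2\eps m_T .
\end{equation}

\begin{lemma}[Estimates for $K$]\label{lem:K}
For $a,r>0$,
\begin{gather}
K(a)\le4N_aY_aY_a^+\le CN_aY_a^2,\qquad \int_a^{2a}K\le CaN_aX_a^2,\label{eq:Kup}\\
\int_0^{4r}K\ge2\iiint_{x<y<z\le2r}\frac{(y-x)^2}{\sqrt{yz}}\dd g(x)\dd g(y)\dd g(z).\label{eq:Kint}
\end{gather}
Suppose that $-s(s\Psi(s))''\ge\eta>0$ on $[0.9a,1.1a]$, and that $U(s)/s-\Psi(s)$ attains its maximum over this interval at $a$. Then
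\begin{equation}\label{eq:Kcontact}
K(a)\ge cM(a/2)\eta^2 .
\end{equation}
\end{lemma}
\begin{proof}
The first term in \eqref{eq:k} vanishes unless $x\le a\le2z$ and $|z-a|\le y$. The second vanishes unless $w\le a\le z\le2y$. Each positive part is at most $\min(y,a)$. Therefore
\begin{equation}\label{eq:kbound}
k\le4\min\big(1,\sqrt{a/x}\big)\,\rho(y/a)\sqrt{a/z}\;\one_{\{z\ge a/2,\ |z-a|\le2y\}} .
\end{equation}
This gives the pointwise bound in \eqref{eq:Kup}. Integration over $[a,2a]$ adds a factor $C\min(y,a)$, and $\min(s,1)\rho(s)\le C\varphi(s)$. This gives the second bound. Integrating the first term of \eqref{eq:k} in $a$ gives \eqref{eq:Kint}.

For \eqref{eq:Kcontact}, take second differences of $U(s)-s\Psi(s)$ with step $0.1a$. Since $U''=-g$, we obtain $\int(0.1a-|\omega-a|)_+\dd g\ge ca\eta$. Thus $g([0.9a,1.1a])\ge c\eta$. Finally, $k\ge c$ when $x\le a/2$ and $y,z\in[0.9a,1.1a]$.
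\end{proof}

As $x\to0$, the kernel $k$ reduces to that of the bilinear form
\[
K_2(g,g')(a)=\iint\frac{\big(\min(y,z)-|\max(y,z)-a|\big)_+}{\sqrt{yz}}\dd g(y)\dd g'(z),\qquad K_2[g]=K_2(g,g).
\]

\begin{lemma}\label{lem:K2}
We have $K_2[\gamma]\equiv\kappa_0$. For nonnegative measures,
\[
K_2(g,g')(a)\le CY_a[g]\,Y_a[g'],\qquad K_2(\gamma,g)(a)\ge c\,g([a,2a]).
\]
\end{lemma}
\begin{proof}
By scaling we may take $a=1$. Integrate in the smaller variable, and put $u=1/\max(y,z)$. This gives
\[
K_2[\gamma]=4\int_0^2\big(1-\sqrt{|1-u|}\big)^2\frac{\dd u}u=4\big[(3-4\log2)+(\pi-3)\big]=\kappa_0 .
\]
The upper bound follows from \eqref{eq:kbound}. For the lower bound, restrict to $y\in[1,2]$ and $z\in[y-\frac12,y]$.
\end{proof}

\section{Comparison with convex barriers}\label{sec:comparison}

For $x\ge0$ and $y,z>0$, now put $d=|y-z|$, $w=y+z-x$, and
\[
\alpha(s)=\sqrt{\min(x,y,z,s_+)/x},\qquad \alpha_\pm=\alpha(x\pm d),\qquad\alpha_0=\alpha(w),\qquad\alpha_*=\alpha_++\alpha_--\alpha_0 .
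\]
At $x=0$ we use the limiting values. Let $G(\cdot,\cdot,\cdot)$ be the symmetric trilinear form associated with $G$. In each term of \eqref{eq:PDE}, take the frequencies of two factors as integration variables. This gives $\C(f)=G[f]-f\,\nu(f,f)$, with
\begin{align*}
3G(h,p,q)(x)&=\iint\big[\alpha_+h(x+d)+\alpha_-h(x-d)+\alpha_0h(w)\big]p(y)q(z)\dd y\dd z,\\
\nu(p,q)(x)&=\iint\alpha_*\,p(y)q(z)\dd y\dd z .
\end{align*}
Define $\B_h(p,q)(x)=3G(h,p,q)(x)-h(x)\nu(p,q)(x)$, and let $b_h(x;y,z)$ be its kernel. Take $y\le z$. If $z\le x$ then $\alpha_-=\alpha_+$, and if $z\ge x$ then $\alpha_0=\alpha_+$. Consequently
\begin{equation}\label{eq:b}
b_h=\begin{cases}
\alpha_+\big[h(x+d)+h(x-d)-2h(x)\big]+\alpha_0\big[h(w)+h(x)\big],&z\le x,\\
\alpha_+\big[h(x+d)+h(w)\big]+\alpha_-\big[h(x-d)-h(x)\big],&z\ge x,
\end{cases}
\end{equation}
and
\begin{equation}\label{eq:loss}
0\le\alpha_*\le2\alpha_+\one_{\{d<x\}} .
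\end{equation}
In particular, $b_h\ge0$ whenever $h$ is nonnegative, convex, and nonincreasing.

\begin{lemma}[The contact identity]\label{lem:contact}
Suppose that $f\ge h\ge0$ and $f(x)=h(x)$. With $e=f-h$, at the point $x$,
\begin{equation}\label{eq:contact}
\C(f)=G[e]+\B_h(e,e)+\B_h(h,e)+\tfrac13\B_h(h,h)-h\big[\nu(h,e)+\tfrac23\nu(h,h)\big].
\end{equation}
If $h$ is convex and supported in $[0,r]$, and $x\le r$, then
\begin{equation}\label{eq:convexcontact}
\C(f)(x)\ge G[e](x)+\tfrac13\B_h(f,f)(x)-4\sqrt r\,h(0)h(x)M(2r).
\end{equation}
Let $\psi\ge0$ be either a function in $C_c^\infty(0,\infty)$ or $\theta(\cdot/r)$. If $h=\lambda\psi$ and $h(x)>0$, then
\begin{equation}\label{eq:bump}
\C(f)(x)\ge G[e](x)-C_\psi\lambda N_1X_1 .
\end{equation}
\end{lemma}
\begin{proof}
Expanding $G[h+e]$ and $\nu(h+e,h+e)$ gives \eqref{eq:contact}. The last bracket is at most $\nu(h,f)$. If $h$ is supported in $[0,r]$, then \eqref{eq:loss} and $\alpha_+\le\sqrt{z/x}$ give
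\[
\nu(h,f)(x)\le4\sqrt x\,\|h\|_\infty M(x+r).
\]
When $b_h\ge0$, the three terms with $\B_h$ sum to at least $\frac13\B_h(f,f)$. This proves \eqref{eq:convexcontact}.

For \eqref{eq:bump}, note that $f\ge\lambda\psi$ implies $\lambda\le C_\psi X_1$. Hence $h\nu(h,f)\le C_\psi\lambda N_1X_1$. This settles the case of $\theta$. If $\psi\in C_c^\infty(0,\infty)$, then \eqref{eq:b} gives $b_h\ge-C_\psi\lambda\sqrt y\,z^2$ for $z\le x$, and $b_h\ge-C_\psi\lambda\min(1,\sqrt y)$ for $z\ge x$. The integrals of these bounds against $f(y)f(z)$ are at least $-C_\psi\lambda N_1X_1$. Since $0\le e,h\le f$, the estimate follows.
\end{proof}

We use this lemma through the following \emph{comparison principle}. Let $f$ be a regularized solution. Let $0\le h\le\eps^{-2}$ be continuous, compactly supported, and $C^1$ in time, with $h<f$ at some time $t_0>0$. Suppose that
\[
\partial_th<\C(f)+\phi\quad\text{at every }(t,x)\text{ with }f(t)\ge h(t)\text{ and }f(t,x)=h(t,x).
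\]
Then $h<f$ at all later times. Indeed, $\sigma=0$ at a first contact point, so $\partial_t(f-h)>0$ there, which is impossible. Since $f>0$ for $t>0$, contact occurs only where $h>0$.

\begin{lemma}[A growing and expanding barrier]\label{lem:barrier}
Let $I_r=[0.6r,0.7r]$ and
\[
\Gamma_r=g(I_r)^2+\int_0^{r/2}(z/r)^{3/2}M(z/2)\dd g(z).
\]
There is $c_0\in(0,1]$ with the following property. Suppose that $\lambda(t),r(t)>0$ are $C^1$ and
\[
0\le\dot r\le c_0\Gamma_r,\qquad r\dot\lambda\le\lambda\big(c_0\Gamma_r-5\lambda M(2r)\big),\qquad\lambda r^{-3/2}\le\eps^{-2}.
\]
If $h=\lambda r^{-3/2}\theta(\omega/r)$ lies strictly below $f$ at a positive time, then it remains so.
\end{lemma}
\begin{proof}
Let $x\le r$ and $y\le z$. Suppose first that $y,z\in I_r$. If $z\le x$, then $w\in[0.2r,0.7r]$. If $z\ge x$, then $x+d\le0.8r$. In both cases \eqref{eq:b} gives $b_h\ge c\lambda r^{-3/2}$.

Suppose next that $2y\le z\le r/2$. If $z\le x$, the second difference of $\theta(\cdot/r)$ is at least $(d/r)^2$. If $z\ge x$, then $w\le3r/4$. In both cases $b_h\ge c\lambda r^{-3/2}(y/r)^{1/2}(z/r)^2$.

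Hence $\frac13\B_h(f,f)\ge2c_0\lambda r^{-5/2}\Gamma_r$ on $[0,r]$ for some $c_0$. At a contact point, \eqref{eq:convexcontact} and the bound $-s\theta'(s)\le\frac12$ give
\[
\C(f)\ge\lambda r^{-5/2}\big[2c_0\Gamma_r-4\theta\lambda M(2r)\big],\qquad
\partial_th\le\lambda r^{-5/2}\big[\tfrac32c_0\Gamma_r-5\theta\lambda M(2r)\big].
\]
The comparison principle applies.
\end{proof}

\section{Bounds uniform in time}\label{sec:uniform}

Let $f$ be a regularized solution on $[0,T]$, with $T\ge1$. For a constant $A\ge1$ to be chosen, and a frequency $B$ that is large depending on $A$, put $\Lambda=\Lambda_B=A(\log B)^{2/3}$. We prove, by descending induction on $B$, the statement
\begin{equation}\label{eq:H}
M(t,B)\le\Lambda_B,\qquad Y_B(t)\le1\qquad(0\le t\le T).\tag{H$_B$}
\end{equation}
It implies $N_a\le2\Lambda$ for $a\le B$, and $K(B)\le C\Lambda$.

Choose a large $B_T\ge T^5$ with $(\log B_T)^{2/3}\ge m_T$. For $B\ge B_T$, \eqref{eq:H} holds because $Y_B\le m_T/\sqrt B$. From now on we assume $\eps\le\eps_0(T)$, where $\eps_0(T)$ is so small that
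\begin{equation}\label{eq:eps}
m_T\le\eps^{-1/2},\qquad 2\eps m_T\le1/\Lambda_B\quad\text{for }B\le B_T^2 .
\end{equation}
In the next four lemmas we assume \eqref{eq:H}, and the constants do not depend on $A$ or $B$.

\begin{lemma}[Lower bounds for the mass]\label{lem:lowmass}
Let $1\le a\le B\le B_T^2$. Then
\begin{align}
X_a(t)&\ge c\Lambda^{-1/2}&&\text{if }t\ge a\Lambda^{-1/2},\label{eq:low1}\\
M(t,a)&\ge c\min\big(\Lambda^{-1/2},\,a^{1/2}\Lambda^{-2}\big)&&\text{if }t\ge1,\label{eq:low2}\\
M(t,a)&\ge c\Lambda^{-1/2}\log a&&\text{if }a\ge\Lambda^5,\ t\ge a^{1/5}.\label{eq:low3}
\end{align}
\end{lemma}
\begin{proof}
Put $\widetilde X_a=X_a+a^{-1}\int_0^t\!\int\omega^{3/2}\sigma$. By \eqref{eq:sink} and \eqref{eq:eps}, $0\le\widetilde X_a-X_a\le1/\Lambda$. Since $\varphi''\ge0$ outside $[1,2]$, \eqref{eq:U} and \eqref{eq:Kup} give
\begin{equation}\label{eq:riccati}
a\,\partial_t\widetilde X_a\ge j_E-C\Lambda\widetilde X_a^2 .
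\end{equation}
This proves \eqref{eq:low1}.

For \eqref{eq:low2}, fix $t\ge1$ and put $\tau=c/(1+\Lambda\widetilde X_1(t))$ with $c$ small. By \eqref{eq:riccati}, $\partial_t(1/\widetilde X_1)\le C\Lambda$. Hence $X_1\le2\widetilde X_1(t)$ on $[t-\tau,t]$. Choose a nonzero $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$, such that $\phi\ge\mu>0$ on its support. By \eqref{eq:bump}, the comparison principle applies to $h(s)=\frac\mu2(s-t+\tau)\psi$ on $[t-\tau,t]$. Thus $M(t,1)\ge c\tau$. Since $X_1\le CM(a)+C\Lambda a^{-1/2}$, we obtain
\[
M(t,a)\big(1+\Lambda M(t,a)+\Lambda^2a^{-1/2}\big)\ge c ,
\]
which gives \eqref{eq:low2}.

For \eqref{eq:low3}, let $R=a^{1/5}$ and integrate \eqref{eq:low1} over $a'\in[1,R]$ against $\dd a'/a'$. This gives $N_R\ge c\Lambda^{-1/2}\log R$. On the other hand, $N_R\le M(a)+2\Lambda\sqrt{R/a}\le M(a)+2/\Lambda$.
\end{proof}

\begin{lemma}[A polynomial lower bound]\label{lem:seed}
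For $R\ge1$ there is $C_R$ such that, if $\Lambda\ge C_R$, then
\[
f(t,\omega)\ge\Lambda^{-C_R}\qquad(0\le\omega\le2R,\quad1/\Lambda\le t\le T).
\]
\end{lemma}
\begin{proof}
We have $N_1X_1\le C\Lambda^2$. Let $\psi\le1$ be as in \eqref{eq:bump}. Suppose that $G[f-h]+\phi\ge\mu$ on the support of $\psi$ at contact times, where $h=\frac\mu2(t-t_1)\psi$. Then comparison applies on a time interval of length $c_\psi\Lambda^{-2}$, and it ends with $f\ge c_\psi\mu\Lambda^{-2}\psi$.

Using $\phi$ as the source, we first obtain $f\ge c\Lambda^{-2}$ on a fixed interval for $t\ge\Lambda^{-2}$. Suppose next that $f\ge\mu_0$ on $[p,q]\subset(0,\infty)$ for $t\ge t_0$, with $\mu_0\le1$. If $h\le\mu_0/2$, then $G[f-h]\ge c\mu_0^3$ on each compact subset of $[0,\infty)\cap(2p-q,2q-p)$. So $f\ge c\mu_0^3\Lambda^{-2}$ on any fixed compact subinterval of $(0,\infty)\cap(2p-q,2q-p)$ for $t\ge t_0+\Lambda^{-2}$.

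After a number of steps depending only on $R$ and $\phi$, the interval contains $[1,4R+1]$. One more step, with $\psi=\theta(\cdot/4R)$, finishes the proof.
\end{proof}

The next lemma excludes concentration. A concentrated mass makes the barrier grow exponentially, and the barrier then forces that mass to carry a flux.

\begin{lemma}[Low frequencies]\label{lem:lowfreq}
Let $R\ge1$, let $B$ be large depending on $R$, and let $J\subset[1/\Lambda,T]$ be an interval of length one. Then
\begin{equation}\label{eq:L3}
\int_JM(t,r)^3\dd t\le C_R\,r\Lambda\log(2+\Lambda/r)\qquad(0<r\le R).
\end{equation}
\end{lemma}
\begin{proof}
Integrating \eqref{eq:V} with $b=B$ gives
\begin{equation}\label{eq:fluxJ}
\int_JK(t,a)\dd t\le Ca\Lambda\qquad(a\le B).
\end{equation}
Fix $r\le2R$. Let $Z=\int\psi(\omega/r)\dd g$, where $\psi$ is smooth and $\one_{[0.62,0.68]}\le\psi\le\one_{[0.6,0.7]}$. Then $\dot Z\le Cr^{-2}\int_0^rK+j_M$, so $\int_J(\dot Z)_+\le C\Lambda$.

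Let $\lambda$ solve
\begin{equation}\label{eq:logistic}
r\dot\lambda=\lambda\big(c_0Z^2-5\lambda M(2r)\big),\qquad\lambda(\min J)=\tfrac12r^{3/2}\Lambda^{-C_R}.
\end{equation}
It decreases whenever $\lambda>Z/5$. We have $Z\le\Lambda$. We also have $Z\le2\eps^{-2}r^{3/2}$, by Lemma~\ref{lem:app} if $r\le\eps$ and by \eqref{eq:eps} if $r\ge\eps$. Thus $\lambda\le\min(\Lambda,\eps^{-2}r^{3/2})$. Lemmas~\ref{lem:seed} and~\ref{lem:barrier} give $f\ge\lambda r^{-3/2}\theta(\omega/r)$ on $J$. Since $\partial_t(1/\lambda)\le5\Lambda/r$, the function $\zeta=\log(\Lambda/\lambda)$ satisfies
\[
0\le\zeta\le C_R\log(2+\Lambda/r).
\]

Each of $(0,0.1r]$, $[0.3r,0.4r]$, and $I_r$ carries mass at least $c\lambda$. In \eqref{eq:Kint}, take one frequency anywhere in $(0,2r]$ and a second in $I_r$. Take the third in $(0,0.1r]$ if the first is at least $0.2r$, and in $[0.3r,0.4r]$ otherwise. The two smallest frequencies then differ by at least $0.1r$. With \eqref{eq:fluxJ}, this yields
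\begin{equation}\label{eq:cost}
\int_J\lambda(Z+\lambda)M(2r)\dd t\le\frac Cr\int_J\int_0^{4r}K\dd a\dd t\le Cr\Lambda .
\end{equation}
By \eqref{eq:logistic}, $c_0Z^3=-rZ\dot\zeta+5\lambda ZM(2r)$. Integration by parts gives
\[
c_0\int_JZ^3\le r\,\sup_J\zeta\,\Big(\Lambda+\int_J(\dot Z)_+\Big)+Cr\Lambda\le C_R\,r\Lambda\log(2+\Lambda/r).
\]
Finally, cover $(0,r]$ by intervals $[0.62r_j,0.68r_j]$, with $r_j$ a geometric sequence, and apply Minkowski's inequality.
\end{proof}

\begin{lemma}[The mass below $\sqrt B$]\label{lem:total}
There is a choice of $A$ such that $M(t,\sqrt B)\le\Lambda/2$ on $[0,T]$ for all sufficiently large $B\le B_T^2$.
\end{lemma}
\begin{proof}
\emph{Step 1: a barrier for $V(a,B)$.} For $1\le a\le B$, set
\[
\Psi(a)=C_1\Big[\Lambda a^{-1/8}+\Lambda^{1/4}\big(\sqrt{\log B}-\sqrt{\log a}\big)+\Lambda^{3/4}\big(2-\sqrt{a/B}\big)\Big].
\]
We claim that $V(t;a,B)<\Psi(a)$ if $C_1$ is large, independently of $A$ and $B$. This is clear in three cases. For $a\le4$ we have $V\le\Lambda$. For $a\ge B/2$ we have $V\le2Y_B\le2$. For $t\le a$ we have $V\le U(a)/a\le m_0+j_E$. Thus a first contact has $4<a<B/2$ and $t>a$.

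With $u=\log a$, we have $-a(a\Psi)''=-(\partial_u^2+\partial_u)\Psi$. So \eqref{eq:Kcontact} applies with
\[
\eta=cC_1\big[\Lambda a^{-1/8}+\Lambda^{1/4}(\log a)^{-1/2}+\Lambda^{3/4}\sqrt{a/B}\big].
\]
If $a\le2\Lambda^5$, then \eqref{eq:low2} gives
\[
K(a)\ge cC_1^2\min\big(\Lambda^{3/2}a^{-1/4},a^{1/4}\big)\ge cC_1^2 ,
\]
and $\Lambda a/B\le1$. If $a\ge2\Lambda^5$, we use \eqref{eq:low3} instead. In both cases $K(a)\ge cC_1^2(1+\Lambda a/B)$. By \eqref{eq:V},
\[
a\,\partial_tV(a,B)\le j_E+C\Lambda a/B-K(a)<0
\]
for large $C_1$. This excludes a first contact.

\emph{Step 2: adding the low frequencies.} Since $\Lambda^{1/4}\sqrt{\log B}=A^{-3/4}\Lambda$, Step 1 gives
\[
V(t;R,B)\le C_1\big(R^{-1/8}+A^{-3/4}+2\Lambda^{-1/4}\big)\Lambda .
\]
Fix $R$ and $A$ so that $C_1(R^{-1/8}+A^{-3/4})\le1/8$. For $t\ge2$, Lemma~\ref{lem:lowfreq} provides $t'\in[t-1,t]$ with $M(t',R)\le C_R(\Lambda\log\Lambda)^{1/3}$. Letting $a\to0$ in \eqref{eq:V}, we obtain
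\[
V(t;0,B)\le M(t',R)+V(t';R,B)+j_M+C\Lambda/B\le\Lambda/4
\]
for large $B$. Now use $M(\sqrt B)\le2V(0,B)$. For $t\le2$, the total mass is at most $m_0+2j_M$.
\end{proof}

The constant $A$ is now fixed, and later constants may depend on it.

\begin{lemma}[The mass near $\sqrt B$]\label{lem:band}
Let $B\le B_T^2$ be large, and assume \textup{(H$_{B'}$)} for all $B'\ge B$. Then $Y_{\sqrt B}(t)\le C\Lambda^{-1/2}$ on $[0,T]$.
\end{lemma}
\begin{proof}
For large constants $C_2,L\ge4$ and $B^{1/4}\le a\le b$, put
\[
\eta(a)=C_2\Lambda^{-1/2}+\Lambda\big(B^{1/4}/a\big)^{1/4},\qquad\Omega(a,b)=\eta(a)\big(L+\log(b/a)\big).
\]
At any time when $V\le\Omega$, we have $g([s,2s])\le CL\eta(s)$ for $s\ge B^{1/4}$. The remaining mass is at most $\Lambda$. Summing over dyadic intervals gives
\begin{equation}\label{eq:Yeta}
Y_a\le CL\eta(a)\qquad(a\ge B^{1/4}).
\end{equation}
Since $\eta(\sqrt B)\le2C_2\Lambda^{-1/2}$ for large $B$, it suffices to prove that $V<\Omega$ on $[0,T]$.

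\emph{Step 1: location of a first contact.} We have $V(a,b)\le\min(m_T,(m_0+j_Et)/a)$. If the claim fails, there are therefore a first time $t$ and a pair $a<b$ with $V(a,b)=\Omega(a,b)$, and $t\ge\sqrt a$. In particular $a\le B_T$. Moreover $a>2B^{1/4}$, since otherwise
\[
V(a,b)\le M(b)\le\Lambda\big(1+\tfrac12\log(b/a)\big)<\Omega(a,b).
\]
Write $\eta=\eta(a)$, $\Theta=b/a$, and $\Lambda'=\Lambda_{\max(B,a)}$.

\emph{Step 2: the inflow at $b$.} Let $E=\int_0^b\omega\dd g$. Since $\partial_bV=E/b^2$, maximality in $b$ gives $E=\eta b$. Hence $L\eta\le V(a,b)\le E/a=\eta\Theta$, that is,
\[
\Theta\ge L .
\]
Also $g([b/2,b])\le2\eta$. For $s>b$, maximality gives
\[
V(b,s)=V(a,s)-V(a,b)\le\eta\log(s/b).
\]
Therefore $Y_b^+\le C\eta$.

By the Cauchy--Schwarz inequality, the part of $Y_b$ coming from $[a,b]$ is at most
\[
(E/b)^{1/2}\big(2V(a,2b)\big)^{1/2}\le C\eta\Theta^{1/2}.
\]
By \eqref{eq:Yeta}, the part coming from $(0,a]$ is at most $C\Theta^{-1/2}L\eta\le C\eta\Theta^{1/2}$. Finally, the hypothesis gives $N_b\le C\Lambda'\log\Theta$. Thus \eqref{eq:Kup} yields
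\[
\frac{K(b)}b\le\frac{C\Lambda'\eta^2}a\,\Theta^{-1/2}\log\Theta ,
\]
with $C$ independent of $L$ and $C_2$.

\emph{Step 3: the outflow at $a$.} Let $\eta_1(s)=\Lambda(B^{1/4}/s)^{1/4}$. For $s\le b$,
\[
-s\,\partial_s^2\big(s\Omega(s,b)\big)=\eta(s)-\tfrac12\eta_1(s)+\tfrac3{16}\eta_1(s)\big(L+\log(b/s)\big)\ge\tfrac12\eta(s).
\]
Estimate \eqref{eq:low3}, with $\max(B,a)$ in place of $B$, gives $M(t,a/2)\ge c\Lambda'$. So \eqref{eq:Kcontact} gives $K(a)\ge c\Lambda'\eta^2$. By \eqref{eq:V},
\[
a\,\partial_tV(a,b)\le j_E-\Lambda'\eta^2\big(c-C\Theta^{-1/2}\log\Theta\big).
\]
Since $\Theta\ge L$ and $\Lambda'\eta^2\ge C_2^2$, this is negative for large $L$ and $C_2$. This is a contradiction.
\end{proof}

\begin{proposition}[Uniform bounds]\label{prop:uniform}
There is $a_0$, independent of $T$ and $\eps\le\eps_0(T)$, such that \eqref{eq:H} holds for all $B\ge a_0$. For $a\ge a_0$ and $t\le T$,
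\begin{gather}
M(t,a)\le C\ell(a)^2,\qquad Y_a(t)\le C/\ell(a),\qquad K(t,a)\le C,\label{eq:upper}\\
M(t,a)\ge c\,\ell(a)^2,\qquad X_a(t)\ge c/\ell(a)\qquad\text{if }t\ge a/\ell(a).\label{eq:lower}
\end{gather}
If $J\subset[0,T]$ is an interval of length $Sa/\ell(a)$ with $S\ge2$, then
\begin{equation}\label{eq:meanflux}
\Big|\frac1{|J|}\int_JK(t,a)\dd t-j_E\Big|\le\frac{C\log S}S .
\end{equation}
\end{proposition}
\begin{proof}
Suppose that \eqref{eq:H} holds for all $B\ge B_1$, where $a_0<B_1\le B_T$. Let $\max(a_0,\sqrt{B_1})\le a\le B_1$, and apply Lemmas~\ref{lem:total} and~\ref{lem:band} with $B=a^2$. Since $\Lambda_{a^2}/2\le\Lambda_a$, they give (H$_a$) and $Y_a\le C/\ell(a)$, provided $a_0$ is large. Starting from $B_1=B_T$, we reach $a_0$ in finitely many steps. This and \eqref{eq:Kup} prove \eqref{eq:upper}. Lemma~\ref{lem:lowmass} with $B=a$ gives \eqref{eq:lower}.

For \eqref{eq:meanflux}, use \eqref{eq:U} at $a$ and at $b=Sa$. With \eqref{eq:sink} and \eqref{eq:eps},
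\[
\Big|\int_J(K(a)-j_E)\dd t\Big|\le\frac1S\Big|\int_J(K(b)-j_E)\dd t\Big|+a\sup_JV(a,b)+1 .
\]
By \eqref{eq:upper}, $K(b)\le C$ and $V(a,b)\le C\log S/\ell(a)$.
\end{proof}

\section{Global existence and the inverse cascade}\label{sec:inverse}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Approximate $g_0$ vaguely by admissible continuous data, and choose $\eps_n\to0$. By \eqref{eq:kbound}, $k$ is bounded. By \eqref{eq:U} and \eqref{eq:sink}, the functions $U_n(t,a)$ are locally uniformly Lipschitz, up to an error tending to zero. A subsequence converges everywhere. Hence $g_n(t)=-\partial_a^2U_n(t)$ converges vaguely for each $t$.

Now let $g$ be any limit solution. The bounds on mass and energy imply $U_n\to U$. The kernel $k$ is continuous on $(0,\infty)^3$. Removing the frequencies outside $[r,1/r]$ changes $K[g_n]$ by at most $Cm_T^2(M_n(t,r)+rm_T)$. Given $t_0>0$, apply Lemma~\ref{lem:lowfreq} with a fixed $B$ such that $1/\Lambda\le t_0$. It shows that $M_n(\cdot,r)$ tends to zero in $L^3(t_0,T)$ as $r\to0$, uniformly for large $n$. The interval $[0,t_0]$ contributes at most $Cm_T^3t_0$ to the time integral. Therefore \eqref{eq:U} converges to \eqref{eq:weak}. The bounds \eqref{eq:upper} pass to the limit by lower semicontinuity.
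\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Use \eqref{eq:weak} at $a$ and at $b=\tau\ge a_0$. By \eqref{eq:upper},
\[
\tau\,\big|\langle K(a)\rangle-U_\phi(a)\big|\le a\,\big|\langle K(\tau)\rangle-j_E\big|+a\sup_sM(s,\tau)\le Ca(\log\tau)^{2/3}.
\]
This is \eqref{eq:fluxlaw}. By concavity, $U_\phi(a)\ge j_Ea$ for $a\le1$. Since $K(a)\le CN_a^3$, the lower bound in \eqref{eq:moments} follows for large $\tau_0$.

By Fatou's lemma, it suffices to prove the upper bounds for regularized solutions on unit intervals $J\subset[1,T]$. Apply Lemma~\ref{lem:lowfreq} with $R=1$ and a fixed $B$. Since
\begin{equation}\label{eq:Nsum}
N_a\le C\sum_{j\ge0,\ 2^ja\le1}2^{-j/2}M(2^ja)+C\sqrt a ,
\end{equation}
\eqref{eq:L3} gives the bound for the third moment.

For the second moment, let $\Xi=\sup_{r\le1}r^{-1/3}\|M(\cdot,r)\|_{L^2(J)}$. It is finite because $f$ is bounded. Integrate $c_0Z^2=-r\dot\zeta+5\lambda M(2r)$ and use \eqref{eq:cost}. For $r\le2$,
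\[
\int_JZ^2\le Cr\log(2+1/r)+C\Big(\int_J\lambda^2M(2r)\Big)^{1/2}\Big(\int_JM(2r)\Big)^{1/2}\le Cr^{2/3}(1+\Xi)^{1/2}.
\]
The covering used for \eqref{eq:L3} gives $\Xi^2\le C(1+\Xi)^{1/2}$. Thus $\Xi\le C$, and \eqref{eq:Nsum} finishes the proof.
\end{proof}

\section{The lower bound in the inertial range}\label{sec:lower}

We first obtain a pointwise lower bound of the correct order.

\begin{lemma}\label{lem:harnack}
If $a$ is large and $Ca/\ell(a)\le t\le T$, then
\[
f(t,\omega)\ge c\,a^{-3/2}/\ell(a)\qquad(0\le\omega\le a).
\]
\end{lemma}
\begin{proof}
The frequencies outside $[s/L,Ls]$ contribute at most $CL^{-1/2}(Y_s+Y_{Ls})$ to $X_s$. By \eqref{eq:upper} and \eqref{eq:lower}, there is a fixed $L$ with $g([s/L,Ls])\ge c/\ell(s)$ for $s\ge a_0$ and $t\ge s/\ell(s)$. Taking $s=r/(2L)$ and using \eqref{eq:lower} again, we find $r_0$ such that
\[
\Gamma_r\ge c\,\ell(r)\qquad(r\ge r_0,\ t\ge r/\ell(r)).
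\]
For $t_1\ge r_0$, define
\[
r(t_1)=r_0,\qquad\dot r=c_1\ell(r),\qquad\lambda=c_1/\ell(r),
\]
with $c_1\le1$ small. Along this path $t\ge r/\ell(r)$, $\dot\lambda\le0$, and $\lambda M(2r)\le Cc_1\ell(r)$. So the hypotheses of Lemma~\ref{lem:barrier} hold. The initial inequality follows from Lemma~\ref{lem:seed}, with a fixed $B$, when $c_1$ is small. The radius reaches $2a$ in time at most $Ca/\ell(a)$, and $t_1\ge r_0$ is arbitrary.
\end{proof}

An \emph{inertial sequence} consists of regularized solutions $f_n$ on $[0,T_n]$ with $\eps_n\le\eps_0(T_n)$, times $t_n\le T_n$, and frequencies $a_n$, such that
\[
a_n\to\infty,\qquad t_n\ell_n/a_n\to\infty,\qquad\text{where }\ell_n=\ell(a_n).
\]
For $s\le0$ and $t=t_n+sa_n/\ell_n$, define
\[
\hat f_n(s,x)=a_n^{3/2}\ell_nf_n(t,a_nx),\qquad\mu_n(s)=M(t,a_n)/\ell_n^2 .
\]
Hats indicate quantities computed from $\hat f_n$. For $x>1/a_n$,
\[
\partial_s\hat f_n=\ell_n^{-3}\C(\hat f_n).
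\]
By Proposition~\ref{prop:uniform}, for fixed $x,\delta>0$, bounded $s$, and large $n$,
\begin{equation}\label{eq:hat}
c\le\mu_n\le C,\qquad\hat Y_x\le C,\qquad\ell_n^{-3}\hat M(\delta)=\mu_n+o(1),
\end{equation}
where $C$ is independent of $x$. In particular,
\begin{equation}\label{eq:tails}
\int_{y\notin[\delta,1/\delta]}\rho(y)\dd\hat g_n\le\sqrt\delta\,\big(\hat Y_\delta+\hat Y_{1/\delta}\big)\le C\sqrt\delta .
\end{equation}

Let $c_*$ be the infimum of $\liminf_n\hat f_n(0,1)$ over all inertial sequences. It is positive by Lemma~\ref{lem:harnack}. Shifting the base point by a bounded amount in $(s,\log x)$ gives another inertial sequence. Hence every inertial sequence satisfies
\begin{equation}\label{eq:cstar}
\hat f_n\ge(c_*-o(1))F\quad\text{locally uniformly on }(-\infty,0]\times(0,\infty).
\end{equation}
The same argument and \eqref{eq:hat} show that $c_*<\infty$. By a diagonal argument, the infimum is attained.

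\begin{lemma}[Reduction to the quadratic operator]\label{lem:reduction}
Along every inertial sequence, locally uniformly in $(s,x)$,
\[
K(t,a_nx)=\mu_n(s)\,K_2[\hat g_n(s)](x)+o(1).
\]
\end{lemma}
\begin{proof}
The left side equals $\ell_n^{-3}K[\hat g_n](x)$. Denote the ordered frequencies by $x_1<y<z$, and fix a small $\delta$. By \eqref{eq:kbound} and \eqref{eq:hat}, the region $x_1>\delta$ contributes $O_\delta(\ell_n^{-3})$. By \eqref{eq:tails}, the region $y\le\sqrt\delta$ contributes $O(\delta^{1/4})$ to either side.

In the remaining region, $k$ differs from $2(y-|z-x|)_+/\sqrt{yz}$ by at most $4\delta/\sqrt{yz}$. Here we used that the second term of \eqref{eq:k} requires $z-y\le x_1$. Since $\int_{y>\sqrt\delta}y^{-1/2}\dd\hat g_n\le C\delta^{-1/4}$, the resulting error is $O(\sqrt\delta)$. Use \eqref{eq:hat}, and let $n\to\infty$ and then $\delta\to0$.
\end{proof}

\begin{lemma}[Strong maximum principle]\label{lem:strong}
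If $\hat f_n(0,1)\to c_*$, then $\hat f_n\to c_*F$ in $L^1$ on compact subsets of $(-\infty,0]\times(0,\infty)$.
\end{lemma}
\begin{proof}
Fix $S\ge2$ and put
\[
D_n(s)=\int_{1/S}^S|\hat f_n(s)-c_*F|\dd x\le C_S .
\]
We show that $\int_{-\tau}^0D_n\to0$ for some $\tau>0$ that depends on $S$ but not on the sequence. This suffices. Indeed, we can then find $s_n\in[-\tau,-\tau/2]$ and $x_n\to1$ with $\hat f_n(s_n,x_n)\to c_*$, move the base point there, and iterate.

\emph{Step 1: the barrier.} Let $L\ge S+4$ be large. Let $F_L$ equal $F$ on $[1/L,L]$, continued by the positive parts of its tangent lines. It is convex, bounded, at most $F$, and supported in $[0,2L]$. For large $n$,
\begin{equation}\label{eq:base}
\hat f_n>(c_*-1/L)F_L\quad\text{on }[-1,0]\times[0,\infty).
\end{equation}
Indeed, Lemma~\ref{lem:harnack} gives $\hat f_n\ge cx_0^{-3/2}>c_*F_L(0)$ on $[0,x_0]$ for a small fixed $x_0$. On $[x_0,2L]$ we use \eqref{eq:cstar}.

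Fix a smooth $\psi$ supported in $[1/2,2]$, with $0\le\psi\le1$ and $\psi(1)=1$. For $-\tau\le s\le0$ set
\begin{gather*}
h=(c_*-\beta(s))F_L+\lambda(s)\psi,\\
\lambda(s)=c_2\int_{-\tau}^sD_n,\qquad\beta(s)=\frac1L+C_3\Big(\lambda(0)+\frac1L\Big)(s+\tau).
\end{gather*}
The constants $c_2$, $C_3$, and $\tau$ are chosen in this order and depend on $S$ but not on $L$. For small $\tau$ we have $\beta\le c_*/2$, the function $h$ is convex and nonincreasing, and $h''\ge c$ on $[1/4,4]$. By \eqref{eq:base}, contact can occur only at a point $x\in[1/2,2]$. Let $e=\hat f_n-h$ at a first contact. By \eqref{eq:contact},
\begin{equation}\label{eq:three}
\C(\hat f_n)(x)\ge\B_h(e,e)+\int\Pi(y)e(y)\dd y-C_L,\qquad\Pi(y)=\int\big(b_h-h(x)\alpha_*\big)h(z)\dd z .
\end{equation}

\emph{Step 2: the linear term.} By \eqref{eq:loss} and $b_h\ge0$, we have $\Pi(y)\ge-C_L\sqrt y\,\one_{\{y\le2L+2\}}$. Since $h$ is Lipschitz, \eqref{eq:b} gives $\Pi(y)=\sqrt{y/x}\,\big(Q[h](x)+O_L(y)\big)$ as $y\to0$, where
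\begin{align*}
Q[h](x)&=\int_0^\infty h(z)\big[h(x+z)+h(|x-z|)-4h(x)\one_{\{z<x\}}\big]\dd z\\
&=2\int_0^{x/2}h(z)\big[h(x+z)+h(x-z)-2h(x)\big]\dd z\\
&\qquad+2\int_{x/2}^\infty h(z)h(x+z)\dd z-4h(x)\int_{x/2}^xh(z)\dd z .
\end{align*}
The second expression converges for $h=F$, and $Q[F]=0$. To see this, take $x=1$ and cut the integrals at $z=\delta$. The functions $F(z)F(1\pm z)$ have primitives $-2(1\pm2z)/\sqrt{z(1\pm z)}$. The result is
\[
\big(4\delta^{-1/2}-8\big)+4\delta^{-1/2}-\big(8\delta^{-1/2}-8\big)+o(1)=o(1).
\]
Comparing $h$ with $(c_*-\beta)F$ in the second expression, we get $|Q[h](x)|\le C(\lambda+1/L)$, with $C$ independent of $L$. By \eqref{eq:hat}, $\ell_n^{-3}\int_0^\delta\sqrt y\,e\dd y=\mu_n+o(1)$ for each fixed $\delta$, while the mass in $[\delta,2L+2]$ is bounded. Hence
\[
\ell_n^{-3}\int\Pi e\dd y\ge-C(\lambda+1/L)-o(1).
\]

\emph{Step 3: the quadratic term.} Let $y\le1/(2S)$ and $1/S\le z\le S$. Then $b_h\ge c_S\sqrt y$. For $z\le x$ this follows from \eqref{eq:b} and the strict convexity of $h$ near $x$. For $z\ge x$ it follows from $h(x+d)\ge c_S$. Using \eqref{eq:hat} and \eqref{eq:cstar},
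\[
\ell_n^{-3}\B_h(e,e)\ge c_S\int_{1/S}^Se\dd z\ge c_SD_n-C_S\lambda-o(1).
\]

\emph{Step 4: conclusion.} For large $n$, \eqref{eq:three} now gives, at the contact point,
\[
\partial_s\hat f_n\ge c_SD_n-C_S(\lambda+1/L),\qquad\partial_sh\le c_2D_n-2^{-3/2}C_3\big(\lambda(0)+1/L\big).
\]
Take $c_2=c_S$ and $C_3=3C_S$. Then no contact occurs. If also $C_3\tau\le1/2$, evaluation at $(0,1)$ gives
\[
\hat f_n(0,1)\ge c_*+\tfrac12\lambda(0)-\tfrac3{2L}.
\]
Thus $\limsup_nc_2\int_{-\tau}^0D_n\le3/L$. Let $L\to\infty$.
\end{proof}

\begin{remark}[The two cascades]
The linear term in \eqref{eq:three} is the only obstruction to comparison. It is harmless here because $Q[\omega^{-3/2}]=0$ and almost all the mass lies at much lower frequencies. For $\omega^{-7/6}$ neither property holds. This is why the method gives less information about the inverse cascade.
\end{remark}

\section{The constant and proof of the direct cascade theorem}\label{sec:direct}

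The coefficient $\mu_n$ is a sum over many frequency scales. We bound it from below by \eqref{eq:cstar} and from above by the energy flux. The two bounds agree.

\begin{proposition}\label{prop:constant}
We have $c_*=C_E$. Along every inertial sequence, $\mu_n\to\frac32C_E$ in $L^1(-S,0)$ for every $S$.
\end{proposition}
\begin{proof}
Fix $S\ge2$ and $\vartheta\in(0,1)$, and let $J_n=[t_n-Sa_n/\ell_n,t_n]$. Any choice of $t\in J_n$ and $a\in[a_n^\vartheta,a_n]$ gives an inertial sequence. So the preceding limits hold uniformly over these points.

\emph{Step 1: a lower bound for $\mu_n$.} We have
\[
\int_{a_n^\vartheta}^{a_n}\frac{\dd a}{a\ell(a)}=\tfrac32\big(1-\vartheta^{2/3}\big)\ell_n^2 .
\]
Integrating \eqref{eq:cstar} and letting $\vartheta\to0$ gives
\begin{equation}\label{eq:mulow}
\mu_n\ge\tfrac32c_*-o(1)\quad\text{uniformly on }[-S,0].
\end{equation}
By Lemmas~\ref{lem:reduction} and~\ref{lem:K2}, $K(t,a_n)\ge\frac32\kappa_0c_*^3-o(1)$ on $J_n$. Using \eqref{eq:meanflux} and letting $S\to\infty$, we obtain $c_*\le C_E$.

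\emph{Step 2: an upper bound for the mean of $\mu_n$.} Let $\gamma_\delta$ be the restriction of $\gamma$ to $[\delta,1/\delta]$, and let $\kappa_\delta=K_2[\gamma_\delta](1)$. Then $\kappa_\delta\uparrow\kappa_0$ as $\delta\to0$. Define a function $p\ge0$, supported in $[\delta,1/\delta]$, by
\[
\int p\dd g=K_2\big(\gamma_\delta,\one_{[\delta,1/\delta]}g\big)(1).
\]
Then $\int p\dd\gamma=\kappa_\delta$. Since the kernel of $K_2$ is nonnegative, $g\ge c\gamma_\delta$ implies $K_2[g](1)\ge2c\int p\dd g-c^2\kappa_\delta$. By \eqref{eq:cstar}, \eqref{eq:mulow}, and Lemma~\ref{lem:reduction},
\[
K(t,a)\ge\tfrac32c_*\Big(2c_*\ell(a)\int p(\omega/a)\dd g(t)-c_*^2\kappa_\delta\Big)-o(1)
\]
for $t\in J_n$ and $a_n^\vartheta\le a\le a_n/\ell_n$.

Let $\langle\cdot\rangle$ denote the average over $J_n$. For these $a$ we have $|J_n|\ell(a)/a\to\infty$, so \eqref{eq:meanflux} gives $\langle K(a)\rangle=j_E+o(1)$. Therefore
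\[
\Big\langle\int p(\omega/a)\dd g\Big\rangle\le\frac1{\ell(a)}\Big(\frac{j_E}{3c_*^2}+\frac{c_*\kappa_\delta}2+o(1)\Big).
\]
Integrate against $\dd a/a$. The left side becomes at least $\kappa_\delta\big\langle g([a_n^\vartheta/\delta,\,\delta a_n/\ell_n])\big\rangle$. By \eqref{eq:upper}, the rest of $M(t,a_n)$ is at most $(C\vartheta^{2/3}+o(1))\ell_n^2$. Letting $n\to\infty$ and then $\vartheta,\delta\to0$, we obtain
\begin{equation}\label{eq:muup}
\limsup_n\frac1S\int_{-S}^0\mu_n\dd s\le\frac{j_E}{2\kappa_0c_*^2}+\frac34c_* .
\end{equation}

\emph{Step 3: a minimizing sequence.} Choose an inertial sequence with $\hat f_n(0,1)\to c_*$. By Lemmas~\ref{lem:strong} and~\ref{lem:K2} and \eqref{eq:tails}, $K_2[\hat g_n](1)\to\kappa_0c_*^2$ in $L^1(-S,0)$. Lemma~\ref{lem:reduction}, \eqref{eq:meanflux}, and \eqref{eq:muup} give
\[
j_E-\frac{C\log S}S\le\frac{j_E}2+\frac34\kappa_0c_*^3 .
\]
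Letting $S\to\infty$ yields $c_*\ge C_E$. Thus $c_*=C_E$, and the right side of \eqref{eq:muup} equals $\frac32C_E$. Together with \eqref{eq:mulow}, this proves the convergence of $\mu_n$.
\end{proof}

The lower bound is now sharp. It remains to exclude short pulses of excess mass, which time averages do not detect.

\begin{lemma}[Vanishing of the excess]\label{lem:excess}
Let $e(s)$, $s\le0$, be nonnegative measures on $(0,\infty)$, and let $U,V,Y$ be computed from $e(s)$. Suppose that, for $0<x<x'$,
\[
\partial_sV(x,x')=-\frac{\Delta(s,x)}x+\frac{\Delta(s,x')}{x'},\qquad c\,e(s)([x,2x])\le\Delta(s,x)\le CY_x(s)\le C' .
\]
Then $e(0)=0$.
\end{lemma}
\begin{proof}
For $x\le S/2$ we have $V(x,S)\le C\log(S/x)$. Integration in time gives
\[
\int_{-S}^0\Delta(s,x)\dd s\le Cx\log(S/x).
\]
Summing over dyadic $x$, we obtain
\begin{equation}\label{eq:avgexcess}
\frac1S\int_{-S}^0e(s)((0,\eta S])\dd s\le C\eta\log(2/\eta)\qquad(0<\eta\le1).
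\end{equation}
In particular, $e(s_1)((0,S])\le C$ for some $s_1\in[-S,-S/2]$. Since $\partial_sV(x,S)\le C/S$, it follows that $V(s;x,S)\le C$ for $-S/2\le s\le0$. Let $x\to0$ and $S\to\infty$. The total mass $m(s)$ of $e(s)$ is thus bounded uniformly in $s$.

We may now let $x'\to\infty$, which gives $\partial_sU(x)=-\Delta(x)$. Hence $m(s)=\lim_{x\to0}U(s,x)/x$ is nonincreasing. Since $\rho(y)^2\le\min(1,y)$, the Cauchy--Schwarz inequality gives $\Delta(x)\le C\sqrt{U(x)/x}$. Therefore
\[
U(s,x)\le2U(0,x)+Cs^2/x .
\]
For $L\ge1$ and $-S\le s\le0$,
\[
m(0)\le m(s)\le e(s)((0,\eta S])+\frac{U(s,LS)}{\eta S}.
\]
Average in $s$ and use \eqref{eq:avgexcess}:
\[
m(0)\le C\eta\log(2/\eta)+\frac{2U(0,LS)}{\eta S}+\frac C{\eta L}.
\]
Since $m(0)$ is finite, $U(0,LS)/S\to0$ as $S\to\infty$. Let $S\to\infty$, then $L\to\infty$, and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:direct}]
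Take any inertial sequence. By \eqref{eq:U} and \eqref{eq:sink},
\[
\partial_s\hat V(x,x')=\frac{j_E-K(t,a_nx)}x-\frac{j_E-K(t,a_nx')}{x'},
\]
up to a term whose time integral tends to zero in absolute value. The right side is bounded. The weights defining $V$ span the continuous, piecewise linear, compactly supported functions that vanish at zero. Hence, along a subsequence, $\hat g_n(s)$ converges vaguely for every $s\le0$.

By \eqref{eq:cstar} and Proposition~\ref{prop:constant}, the limit is $C_E\gamma+e(s)$ with $e(s)\ge0$. By \eqref{eq:hat}, $Y_x[e(s)]\le C$. Lemma~\ref{lem:reduction}, \eqref{eq:tails}, and the convergence of $\mu_n$ allow us to pass to the limit in the equation. Since $\frac32\kappa_0C_E^3=j_E$, the measure $e$ satisfies the equation of Lemma~\ref{lem:excess} with
\[
\Delta=\tfrac32C_E\,K_2(e,\,2C_E\gamma+e).
\]
The required bounds on $\Delta$ follow from Lemma~\ref{lem:K2}. Thus $e(0)=0$, and $\hat g_n(0)((1,2))\to C_E\log2$.

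This limit and \eqref{eq:cstar} hold along every inertial sequence. Consequently, for each $\eta$ there is $R$ such that \eqref{eq:direct} holds for all regularized solutions with $\eps\le\eps_0(T)$, whenever $a\ge R$ and $Ra/\ell(a)\le t\le T$. Both inequalities are preserved under vague limits. This proves \eqref{eq:direct} for limit solutions.

Finally, fix $\vartheta\in(0,1)$. For large $t$, \eqref{eq:direct} applies on the whole range $[t^\vartheta,t]$, which therefore carries the mass
\[
\big(\tfrac32C_E(1-\vartheta^{2/3})+o(1)\big)(\log t)^{2/3}.
\]
By Theorem~\ref{thm:exist}, the mass below $t^\vartheta$ is at most $C\vartheta^{2/3}(\log t)^{2/3}$. The mass above $t$ is at most $(m_0+j_Et)/t$. Letting $\vartheta\to0$ completes the proof.
\end{proof}

\appendix
\section{Justification of the regularized problem}

\begin{lemma}\label{lem:app}
Let $f(0)$ be continuous and compactly supported in $[0,\infty)$, with $0\le f(0)\le\eps^{-2}$. Then \eqref{eq:reg} has a unique global solution that is $C^1$ in time with values in the continuous functions with finite norm $\|f\|=\sup_{\omega\ge0}(1+\omega)^3|f|$. It satisfies $f>0$ for $t>0$, and $f\le2\eps^{-2}$ for $\omega\le\eps$.
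\end{lemma}
\begin{proof}
In the gain term, one of $\omega_3,\omega_4$ is at least $\omega_1/2$. Together with \eqref{eq:loss}, this gives
\begin{equation}\label{eq:tame}
\|G[f]\|\le C\|f\|_{L^1}^2\|f\|,\qquad|\nu(f,f)|\le2\|f\|_{L^1}^2 ,
\end{equation}
and the corresponding multilinear bounds. The formulas of Section~\ref{sec:comparison} show that $G[f]$ and $\nu(f,f)$ are continuous on $[0,\infty)$. The right side of \eqref{eq:reg} is therefore locally Lipschitz, and a local solution exists.

The equation has the form $\partial_tf=\chi_1(G[f]+\phi)-\nu(f,f)f$ with $0\le\chi_1\le1$, so it preserves nonnegativity. For $\omega\le\eps$ and $f\ge2\eps^{-2}$ we have $\chi_1=0$ and $\nu\ge0$. This gives the upper bound. With the bound on the mass, it follows that
\[
\|f(t)\|_{L^1}\le2\eps^{-1}+\eps^{-1/2}(m_0+j_Mt).
\]
Now \eqref{eq:tame} and Gronwall's inequality show that the solution is global.

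If $f(t,\omega)=0$ at some $t>0$, then $0\ge\partial_tf=G[f]+\phi$ at that point. Hence $f(t)>0$ wherever $\phi>0$. If $f(t)>0$ on an interval $(p,q)$, then $G[f]>0$ on $[0,\infty)\cap(2p-q,2q-p)$, and so $f(t)>0$ there. Iteration covers $[0,\infty)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CDG} C. Collot, H. Dietert, and P. Germain, Stability and cascades for the Kolmogorov--Zakharov spectrum of wave turbulence, \emph{Arch. Ration. Mech. Anal.} 248 (2024); arXiv:2208.00947.
\bibitem{CKN} G. Costa, G. Krstulovic, and S. Nazarenko, Stability of inverse cascade in NLS wave turbulence, arXiv:2610.19935.
\bibitem{DH} Y. Deng and Z. Hani, Full derivation of the wave kinetic equation, \emph{Invent. Math.} 233 (2023).
\bibitem{DNPZ} S. Dyachenko, A. C. Newell, A. Pushkarev, and V. E. Zakharov, Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schr\"odinger equation, \emph{Physica D} 57 (1992).
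\bibitem{EMV1} M. Escobedo, S. Mischler, and J. J. L. Vel\'azquez, On the fundamental solution of a linearized Uehling--Uhlenbeck equation, \emph{Arch. Ration. Mech. Anal.} 186 (2007).
\bibitem{EMV2} M. Escobedo, S. Mischler, and J. J. L. Vel\'azquez, Singular solutions for the Uehling--Uhlenbeck equation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 138 (2008).
\bibitem{EVN} M. Escobedo and J. J. L. Vel\'azquez, Finite time blow-up and condensation for the bosonic Nordheim equation, \emph{Invent. Math.} 200 (2015); arXiv:1206.5410.
\bibitem{EV} M. Escobedo and J. J. L. Vel\'azquez, On the theory of weak turbulence for the nonlinear Schr\"odinger equation, \emph{Mem. Amer. Math. Soc.} 238 (2015); arXiv:1305.5746.
\bibitem{IMS} C. Imbert, C. Mouhot, and L. Silvestre, Gaussian lower bounds for the Boltzmann equation without cutoff, \emph{SIAM J. Math. Anal.} 52 (2020).
\bibitem{KV} A. H. M. Kierkels and J. J. L. Vel\'azquez, On the transfer of energy towards infinity in the theory of weak turbulence for the nonlinear Schr\"odinger equation, \emph{J. Stat. Phys.} 159 (2015); arXiv:1410.2073.
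\bibitem{KNV} A. Kiselev, F. Nazarov, and A. Volberg, Global well-posedness for the critical 2D dissipative quasi-geostrophic equation, \emph{Invent. Math.} 167 (2007).
\bibitem{Kr} R. H. Kraichnan, Inertial-range transfer in two- and three-dimensional turbulence, \emph{J. Fluid Mech.} 47 (1971).
\bibitem{Naz} S. Nazarenko, \emph{Wave Turbulence}, Lecture Notes in Physics 825, Springer, 2011.
\bibitem{PW} A. Pulvirenti and B. Wennberg, A Maxwellian lower bound for solutions to the Boltzmann equation, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem{Wang} J. Wang, Global stability of the Kolmogorov--Zakharov spectrum for the wave kinetic equation, arXiv:2610.34359.
\bibitem{ZLF} V. E. Zakharov, V. S. L'vov, and G. Falkovich, \emph{Kolmogorov Spectra of Turbulence I}, Springer, 1992.
\bibitem{ZSKN1} Y. Zhu, B. Semisalov, G. Krstulovic, and S. Nazarenko, Direct and inverse cascades in turbulent Bose--Einstein condensates, \emph{Phys. Rev. Lett.} 130 (2023); arXiv:2208.09279.
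\bibitem{ZSKN2} Y. Zhu, B. Semisalov, G. Krstulovic, and S. Nazarenko, Self-similar evolution of wave turbulence in Gross--Pitaevskii system, \emph{Phys. Rev. E} 108 (2023); arXiv:2305.03924.
\end{thebibliography}
\end{document}
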